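\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\Z{\mathbb{Z}}
\def\q{\mathfrak{q}}
\def\eps{\varepsilon}
\def\but{\setminus}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{Cables and wild concordance of links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two links are called {\it $I$-equivalent} if they cobound disjoint topologically embedded annuli in $S^3\times I$, which may be wild everywhere. By a theorem of Giffen, every knot is $I$-equivalent to the unknot, and every two-component link with linking number $1$ and an unknotted component is $I$-equivalent to the Hopf link. Is the same true of all links with linking number $1$? We show that it is not. If the $(2,2)$-cable of a knot $J$ is $I$-equivalent to the Hopf link, then $J$ satisfies the Fox--Milnor condition; these cables fall into infinitely many classes. This follows from a Fox--Milnor theorem for wild annuli, valid for those factors of the multivariable Alexander polynomial that remain suitably nontrivial at $t_i=1$ for each $i$. We also show that for each nonzero linking number there are continuum many $I$-equivalence classes of wild links which contain no PL link.
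\end{abstract}
\maketitle

\section{Introduction}

Links are ordered and oriented. They are topological embeddings in $S^3$, possibly wild, unless they are said to be PL.

\subsection{$I$-equivalence}
An {\it $I$-equivalence} between $m$-component links $L_0$ and $L_1$ is a union $A=A_1\sqcup\dots\sqcup A_m$ of topologically embedded oriented annuli in $S^3\times I$, meeting the boundary exactly in $\partial A$, such that $A_i$ joins the $i$th components of $L_0\times\{0\}$ and $L_1\times\{1\}$. No local flatness is assumed.

\begin{example}\label{local}
Tying a local knot in a component does not change the $I$-equivalence class: use an annulus with one cone point. For the theory of PL annuli with such points see Rolfsen \cite{Ro}.
\end{example}

\begin{example}\label{giffen}
Giffen proved that every knot in a solid torus which generates its first homology is $I$-equivalent in it to the core (see \cite{Hi} and \cite[Appendix]{M24}). It follows that every knot, however wild, is $I$-equivalent to the unknot \cite{M24}. It also follows that a two-component link with linking number $1$ is $I$-equivalent to the Hopf link as soon as one of its components is a PL unknot. Such a link need not be concordant or isotopic to the Hopf link; for isotopy see \cite{MR}.
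\end{example}

\subsection{The case of linking number one}
Stallings \cite{St} proved that the lower central quotients of the link group are invariants of $I$-equivalence, and Casson \cite{Ca} deduced the same for Milnor's $\bar\mu$-invariants. For linking number $0$ there are also Cochran's derived invariants \cite{Co}. Melikhov \cite{M21} extended them to wild links, and so obtained uncountably many $I$-equivalence classes of links with linking number $0$.

None of this applies to two-component links with linking number $1$. All nilpotent quotients of their groups are abelian, and their $\bar\mu$-invariants contain nothing beyond the linking number. The known results point the other way: besides Giffen's theorem, there is the theorem of Davis \cite{Da} that a two-component PL link with Alexander polynomial $1$ is topologically concordant to a Hopf link. This leaves the following question.

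\begin{problem}\label{problem}
Is every two-component link with linking number $1$ $I$-equivalent to the Hopf link? Is it at least $I$-equivalent to a PL link?
\end{problem}

With isotopy in place of $I$-equivalence, the second question has a negative answer \cite[Theorem 1]{M24}. However, that theorem applies also to links with an unknotted component, so its obstruction cannot survive $I$-equivalence.

\subsection{Main results}
We answer both questions in the negative. For a PL knot $J$ let $L_J$ be its $(2,2)$-cable, that is, the link formed by $J$ and a parallel copy having linking number $1$ with it. The unknot gives the Hopf link. We write $\doteq$ for equality up to a unit.

\begin{mainthm}\label{cables}
(a) If $L_J$ is $I$-equivalent to $L_{J'}$, then $\Delta_J(t)\Delta_{J'}(t)\doteq h(t)h(t^{-1})$ for some $h\in\Z[t^{\pm1}]$.

(b) If $\Delta_J(t)$ is not of the form $h(t)h(t^{-1})$ up to a unit, then $L_J$ is not $I$-equivalent to any PL link having a component with Alexander polynomial $1$.
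\end{mainthm}

Thus the $(2,2)$-cable of the trefoil is not $I$-equivalent to the Hopf link. The torus knots $T(2,p)$, for odd primes $p$, have distinct irreducible Alexander polynomials, so their cables are pairwise not $I$-equivalent.

\begin{mainthm}\label{wild}
For each $\ell\ne0$ there are continuum many two-component links with linking number $\ell$ which are $I$-equivalent neither to each other nor to any PL link. The second component can be taken to be the PL figure-eight knot, and the first to be locally PL except at one point.
\end{mainthm}

\subsection{A Fox--Milnor condition}
Let $\Lambda=\Z[t_1^{\pm1},\dots,t_m^{\pm1}]$, $m\ge2$, with the involution $\bar t_i=t_i^{-1}$. A {\it prime} of a unique factorization domain will mean a prime element up to units, or the ideal that it generates. A prime $f$ is {\it symmetric} if $\bar f\doteq f$.

For a PL link $L=(K_1,\dots,K_m)$ let $\Delta_L$ be the order of the torsion submodule of $H_1(S^3\but L;\Lambda)$. This is the usual Alexander polynomial whenever the latter is nonzero. Let
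\[T_i=\prod_{j\ne i}t_j^{\lk(K_i,K_j)}.\]
We call a symmetric prime $f\in\Lambda$ {\it persistent} (for the given linking numbers) if for each $i$ the polynomial $f|_{t_i=1}$ is nonzero and has a symmetric prime factor of odd multiplicity which does not divide $T_i-1$.

\begin{mainthm}\label{fm}
If PL links $L_0$ and $L_1$ are $I$-equivalent, then every persistent prime has even multiplicity in $\Delta_{L_0}\Delta_{L_1}$.
\end{mainthm}

The corresponding statement for locally flat annuli is due to Fox--Milnor \cite{FM}, Kawauchi \cite{Ka} and Nakagawa \cite{Na}, and does not need persistence. For wild annuli a condition is needed for every $i$. For instance, tying a local trefoil in the first component of the Hopf link creates the factor $t_1^2-t_1+1$, which satisfies the condition for $i=2$ only.

The proof has two ingredients.
\begin{itemize}
\item All equivariant intersection numbers in the complement of $A$ vanish (Lemma \ref{form}). This is seen by expanding at $t_1=\dots=t_m=1$, using the homology equivalence that underlies Stallings' theorem.
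\item If we expand in $t_i-1$ only, then a compact manifold with $A_i$ removed still satisfies Poincar\'e duality with finitely generated homology (Lemmas \ref{finite} and \ref{removal}). Here the other variables need not be close to $1$.
\end{itemize}
Different annuli require different completions of $\Lambda$. They can be compared because the annuli are separated by compact $3$-manifolds, whose homology is defined over $\Lambda$ itself. Theorems \ref{fm} and \ref{cables} are proved in \S\ref{pl-section}, and Theorem \ref{wild} in \S\ref{wild-section}.

\begin{remark}
The invariants in Theorem \ref{fm} take values in $\Z/2$, and we do not claim that they are complete. They do not decide, for example, whether $L_{J\#J}$ is $I$-equivalent to the Hopf link.
\end{remark}

\section{A parity lemma}

If $O$ is a discrete valuation ring (DVR) and $H$ is a finitely generated graded $O$-module, let $|H|$ be the length of its torsion submodule, summed over all degrees. A chain complex is {\it perfect} if it is homotopy equivalent to a bounded complex of finitely generated free modules. For a perfect complex $C$ over $O$ the universal coefficient theorem gives $|H^*(C)|=|H_*(C)|$, and identifies $H^j(C)$ modulo torsion with $\Hom(H_j(C),O)$.

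The following is a form of the Fox--Milnor argument which allows homology of positive rank (compare \cite{Ka}).

\begin{lemma}\label{parity}
Let $O$ be a DVR with involution, and let $B\subset C$ be a degreewise split inclusion of $O$-complexes such that $B$, $C$ and $C/B$ are perfect. Suppose that there are conjugate-linear isomorphisms
\[H_j(B)\cong H^{3-j}(B),\quad H_j(C)\cong H^{4-j}(C/B),\quad H_j(C/B)\cong H^{4-j}(C)\]
which identify the two long exact sequences up to signs. If the map $H_2(C)\to H_2(C/B)$ has torsion image, then $|H_*(B)|$ is even.
\end{lemma}

\begin{proof}
Regard the long exact homology sequence as a bounded acyclic complex $S$. Let $T$ be its torsion subcomplex and $F=S/T$. Then $H_*(F)$ is $H_*(T)$ up to a shift. Since $|H_*(C/B)|=|H^*(C)|=|H_*(C)|$, we have
\[|H_*(B)|\equiv|T|\equiv|H_*(T)|=|H_*(F)|\pmod2.\]
By the last hypothesis $F=F'\oplus F''$, where $F'$ and $F''$ are the quotients by torsion of
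\[\dots\to H_3(C/B)\to H_2(B)\to H_2(C)\quad\text{and}\quad H_2(C/B)\to H_1(B)\to H_1(C)\to\dots\]
The given isomorphisms identify the second sequence with $H^2(C)\to H^2(B)\to H^3(C/B)\to\dots$. So $F''$ is conjugate to $\Hom(F',O)$, up to signs. Hence $|H_*(F'')|=|H_*(F')|$, and $|H_*(F)|$ is even.
\end{proof}

\section{Completed homology}\label{completion}

Every space $V$ below comes with a class in $H^1(V;\Z^m)$, and hence with a $\Z^m$-cover $\tilde V$. For a $\Lambda$-algebra $S$ we use the singular chain complex $C_*(V;S)=C_*(\tilde V)\otimes_\Lambda S$ and its $S$-dual. If $S$ has a compatible involution, Poincar\'e duality with coefficients in $S$ is conjugate-linear.

Fix a symmetric prime $\pi$ of $\Z[t_2^{\pm1},\dots,t_m^{\pm1}]$, and let $D$ be the localization of this ring at $(\pi)$. Thus $D$ is a DVR. Let
\[R=D[[u]],\qquad R_k=R/(u^k).\]
These are $\Lambda$-algebras via $t_1=1+u$, and the involution extends to them by $\bar u=-u/(1+u)$. The ring $R$ is a regular local ring with maximal ideal $(u,\pi)$, and in particular a unique factorization domain. Note that $R_1=D$, with $t_1$ acting trivially.

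\begin{lemma}\label{finite}
Let $C$ be a complex of free $R$-modules such that $H_*(C/uC)$ is finitely generated, and let $\hat C=\varprojlim C/u^kC$. Then

(a) $\hat C$ is perfect;

(b) $H_*(\hat C)=\varprojlim H_*(C/u^kC)$ and $H^*\big(\Hom(\hat C,R)\big)=\varprojlim H^*\big(\Hom(C,R_k)\big)$.
\end{lemma}

This is standard, but the proof is short.

\begin{proof}[Proof. (a)]
Let $Z_j$ and $B_j$ be the cycles and boundaries of $C/uC$; they are free $D$-modules. Choose a finitely generated direct summand $Z'_j\subset Z_j$ which maps onto the homology, with $Z_j'=0$ if the homology vanishes. Then $B_j\to Z_j/Z'_j$ is a split surjection, so $Z_j=Z'_j\oplus B''_j$ with $B''_j\subset B_j$. It follows that $C/uC=P\oplus Q\oplus dQ$, where $P$ is a finitely generated subcomplex and $Q$ is a graded free submodule on which $d$ is injective.

Lift bases of $P$ and $Q$ to $\hat C$, and lift the resulting basis of $dQ$ by applying $d$. These lifts define a map $(P\oplus Q\oplus dQ)[[u]]\to\hat C$ of graded modules. In each degree both modules are $u$-adically complete and have no $u$-torsion, and the map is bijective modulo $u$; so it is bijective. The image of $(Q\oplus dQ)[[u]]$ is a contractible, degreewise split subcomplex with a finitely generated free quotient.
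\end{proof}

\begin{proof}[(b)]
Since $\hat C/u^k\hat C=C/u^kC$, by (a) it suffices to consider a finitely generated free complex $P$ and its dual. There are exact sequences
\[0\to H_j(P)/u^kH_j(P)\to H_j(P/u^kP)\to\ker\big(u^k|_{H_{j-1}(P)}\big)\to0.\]
The bonding maps on the right are multiplications by $u$. As $H_*(P)$ is finitely generated, the limit on the right is $0$ and the limit on the left is $H_j(P)$.
\end{proof}

If $H_*(V;R_1)$ is finitely generated, let $\hat H_*(V)=\varprojlim H_*(V;R_k)$, and for a prime $\q$ of $R$ let
\[\eps_\q(V)=|\hat H_*(V)\otimes_RR_\q|\in\Z/2.\]
If $V$ is homotopy equivalent to a finite complex and $f$ is a prime of $\Lambda$, let
\[\eps_f(V)=|H_*(V;\Lambda_{(f)})|\in\Z/2.\]
We call $\q$ {\it transcendental} if $\q\cap\Lambda=0$. Since $\Lambda$ is countable, all but countably many primes of $R$ are transcendental.

\begin{lemma}\label{branch}
Let $V$ be homotopy equivalent to a finite complex.

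(a) If $\q$ is transcendental, then $\eps_\q(V)=0$.

(b) If $f$ is a symmetric prime of $\Lambda$ such that $f|_{t_1=1}$ is nonzero and contains $\pi$ with odd multiplicity, then $\eps_f(V)=\eps_\q(V)$ for some symmetric prime $\q$ of $R$.
\end{lemma}

\begin{proof}[Proof. (a)]
By Lemma \ref{finite}(b), $\hat H_*(V)\otimes R_\q=H_*(V;R_\q)$ for every $\q$. If $\q$ is transcendental, $R_\q$ contains the field of fractions of $\Lambda$, so this module is free.
\end{proof}

\begin{proof}[(b)]
For $r\in R\but(u)$ let $v(r)$ be the multiplicity of $\pi$ in $r|_{u=0}$. Then $v(\bar r)=v(r)$. Factor $f\doteq\prod\q^{e_\q}$ in $R$. We have $e_{\bar\q}=e_\q$, and $v(f)=\sum e_\q v(\q)$ is odd. Hence $e_\q$ is odd for some symmetric $\q$.

The prime ideal $\q\cap\Lambda$ contains $f$, lies in the height two prime $(t_1-1,\pi)$, and does not contain $t_1-1$. So it equals $(f)$. Thus $\Lambda_{(f)}\subset R_\q$ is an extension of DVRs. It is flat and multiplies lengths by the odd number $e_\q$.
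\end{proof}

\section{Complements of wild annuli}

We keep the notation of \S\ref{completion}.

\begin{lemma}\label{removal}
Let $N$ be a compact oriented manifold, and let $A\subset N$ be such that both $A$ and $A\cap\partial N$ are finite disjoint unions of topologically embedded annuli or circles. Let $Z=N\but A$ be given a class in $H^1(Z;\Z^m)$ whose last $m-1$ coordinates are extended over $N$. Suppose that $\pi\nmid T-1$ whenever $T$ is the resulting monodromy around a component of $A$ or of $A\cap\partial N$. Then

(a) $H_*(Z;R_1)\to H_*(N;R_1)$ and $H_*(\partial Z;R_1)\to H_*(\partial N;R_1)$ are isomorphisms;

(b) for each $k$, the map $H^*_c(\,\cdot\,;R_k)\to H^*(\,\cdot\,;R_k)$ is an isomorphism for $Z$, $\partial Z$ and $(Z,\partial Z)$.
\end{lemma}

\begin{proof}[Proof. (a)]
The local system $R_1$ is defined on all of $N$. With these coefficients consider the exact sequence of sheaf cohomology
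\[\dots\to H^j_c(Z)\to H^j(N)\to H^j(A)\to\dots,\]
which holds for every closed subset $A$ (see \cite{Br}). The groups $H^*(A)$ depend only on the space $A$ and the local system on it, and they vanish since $T-1$ is a unit in $R_1$. Hence $H^*_c(Z)\cong H^*(N)$. Similarly $H^*_c(\partial Z)\cong H^*(\partial N)$, and so $H^*_c(Z,\partial Z)\cong H^*(N,\partial N)$. Now apply Poincar\'e duality, which is natural for open inclusions.
\end{proof}

\begin{proof}[(b)]
By (a), $C_*(Z;R_1)\to C_*(N;R_1)$ is a homotopy equivalence. So for $k=1$ the map in question is a composition of isomorphisms $H^*_c(Z)\to H^*(N)\to H^*(Z)$. The same holds for $\partial Z$, and hence for the pair. The general case follows by the five lemma from the exact sequences $0\to R_{k-1}\to R_k\to R_1\to0$.
\end{proof}

Now let $A=A_1\sqcup\dots\sqcup A_m$ be an $I$-equivalence between $L_0$ and $L_1$. Let $W=S^3\times I\but A$ and $W_j=(S^3\but L_j)\times\{j\}$. Both $S^3\times[0,1)$ and $A\but(L_1\times\{1\})$ have trivial compactly supported cohomology. Hence by duality
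\begin{equation}\label{stallings}
H_*(W,W_0;\Z)=0,
\end{equation}
as in \cite{St}. We give $W$ the class in $H^1(W;\Z^m)$ whose $i$th coordinate is Alexander dual to $A_i$. This coordinate is defined on the whole complement of $A_i$, and on $W_0$ and $W_1$ it is the linking number with the $i$th component.

\begin{lemma}\label{form}
For each $k$ the intersection form $H_2(W;R_k)\times H_2(W;R_k)\to R_k$ is zero.
\end{lemma}

\begin{proof}
Let $\Lambda_k=\Lambda/(t_1-1)^k$. Let $\mathfrak a\subset\Lambda_k$ be the ideal generated by all the $t_i-1$, and let $S_n=\Lambda_k/\mathfrak a^n$. The local system $S_n$ has a finite filtration with constant quotients. So \eqref{stallings} implies $H_*(W,W_0;S_n)=0$. Thus all of $H_2(W;S_n)$ comes from the boundary, and the intersection form over $S_n$ vanishes.

Consequently the form over $\Lambda_k$ takes values in $\bigcap_n\mathfrak a^n$. This intersection is zero, since $\Lambda_k$ embeds in $\Z[[t_2-1,\dots,t_m-1]][u]/(u^k)$. Finally, $R_k$ is a localization of $\Lambda_k$, so $H_2(W;R_k)$ is generated by the image of $H_2(W;\Lambda_k)$.
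\end{proof}

\begin{proposition}\label{key}
Let $N\subset S^3\times I$ be a compact $4$-dimensional PL submanifold which is a neighborhood of $A_1$ and is disjoint from $A_2,\dots,A_m$. If $\pi\nmid T_1-1$, then $\eps_\q(\partial N\but A_1)=0$ for every symmetric prime $\q$ of $R$.
\end{proposition}

\begin{proof}
Lemma \ref{removal} applies to $Z=N\but A_1$, since the monodromy around $A_1$ is $T_1$. Let $B\subset C$ be the $u$-adic completions of $C_*(\partial Z;R)\subset C_*(Z;R)$. This inclusion is degreewise split, and $C/B$ is the completion of $C_*(Z,\partial Z;R)$. All three complexes are perfect by Lemmas \ref{removal}(a) and \ref{finite}(a).

By Poincar\'e duality and Lemma \ref{removal}(b), the homology sequence of $(Z,\partial Z)$ over $R_k$ is conjugate-linearly isomorphic, up to signs, to its ordinary cohomology sequence. These isomorphisms commute with the reductions $R_{k+1}\to R_k$. By Lemma \ref{finite}(b), their limits identify the homology and cohomology sequences of $(C,B)$.

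The resulting composition $H_2(C)\to H_2(C/B)\cong H^2(C)\to\Hom(H_2(C),R)$ is the limit of the intersection forms of $Z$ over the $R_k$. It vanishes by Lemma \ref{form}, because $Z\subset W$.

Now localize at $\q$. This commutes with homology and, the complexes being perfect, with cohomology. Over the DVR $R_\q$ the kernel of the evaluation map on $H^2$ is torsion. So the map $H_2(C)\to H_2(C/B)$ acquires a torsion image, and Lemma \ref{parity} applies.
\end{proof}

We will apply Proposition \ref{key} to the following decomposition. Suppose that all components of $L_0$ and $L_1$, except possibly the first ones, are PL. By adding collars we may assume that $A$ is a product near $S^3\times\partial I$. Then for $i\ge2$ the annulus $A_i$ lies in a compact polyhedron which coincides with $A_i$ near $S^3\times\partial I$, and these polyhedra can be chosen disjoint from each other and from $A_1$. Let $N_2,\dots,N_m$ be their small regular neighborhoods, let $Y_i$ be the frontier of $N_i$, and let $N_1$ be the closure of the complement of $N_2\cup\dots\cup N_m$.

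Each $Y_i$ is a compact $3$-manifold bounded by two tori, and
\begin{equation}\label{pieces}
\partial N_i\but A_i\simeq Y_i\quad(i\ge2),\qquad \partial N_1\but A_1=V_0\cup V_1\cup Y_2\cup\dots\cup Y_m.
\end{equation}
Here $V_j\simeq S^3\but L_j$, and the pieces are glued along the boundary tori of the $Y_i$.

\section{PL links and cables}\label{pl-section}

\begin{proof}[Proof of Theorem \ref{fm}]
Let $f$ be persistent. All the spaces in \eqref{pieces} are homotopy equivalent to finite complexes. For each $i$, apply Proposition \ref{key} and Lemma \ref{branch}(b) with the index $i$ in the role of $1$, and with $\pi$ the factor of $f|_{t_i=1}$ given by persistence. We get
\[\eps_f(\partial N_i\but A_i)=0,\qquad i=1,\dots,m.\]
In particular, $\eps_f(Y_i)=0$ for $i\ge2$.

Each $t_i-1$ is a unit in $\Lambda_{(f)}$, so the gluing tori in \eqref{pieces} are acyclic over this ring. By the Mayer--Vietoris sequence,
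\[0=\eps_f(\partial N_1\but A_1)=\eps_f(V_0)+\eps_f(V_1).\]
It remains to identify $\eps_f(V_j)$. We have $H_0(V_j;\Lambda_{(f)})=0$. Since $V_j$ is homotopy equivalent to a $2$-complex, its $H_2$ is torsion-free and its higher homology vanishes. So $\eps_f(V_j)$ is the parity of the multiplicity of $f$ in $\Delta_{L_j}$.
\end{proof}

\begin{lemma}\label{cable}
Let $g\in\Z[t^{\pm1}]$ be a symmetric prime with $g(1)=\pm1$. Then $f=g(t_1t_2)$ is persistent for linking number $1$, and its multiplicity in $\Delta_{L_J}$ equals that of $g$ in $\Delta_J$.
\end{lemma}

\begin{proof}
Since $t_1t_2$ and $t_2$ form a system of Laurent variables, $f$ is a symmetric prime. We have $f|_{t_1=1}=g(t_2)$, which does not divide $T_1-1=t_2-1$, and similarly with the indices interchanged.

The exterior of $L_J$ is the union, along a torus, of the exterior of $J$ and the product of a pair of pants with a circle. The monodromy around this circle is $t_1t_2$, and $t_1t_2-1$ is a unit in $\Lambda_{(f)}$. So the product and the torus are acyclic over $\Lambda_{(f)}$. The meridian of $J$ also has monodromy $t_1t_2$. Hence
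\[H_1(S^3\but L_J;\Lambda_{(f)})\cong H_1(S^3\but J;\Z[t^{\pm1}])\otimes\Lambda_{(f)},\]
where $t$ acts on $\Lambda_{(f)}$ as $t_1t_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cables}. (a)]
Every prime factor $g$ of $\Delta_J\Delta_{J'}$ has $g(1)=\pm1$. The symmetric ones have even multiplicities by Lemma \ref{cable} and Theorem \ref{fm}. The others occur in conjugate pairs.
\end{proof}

\begin{proof}[(b)]
Some symmetric prime $g$ has odd multiplicity in $\Delta_J$. If $L_J$ is $I$-equivalent to a PL link $L=(K_1,K_2)$, then $g(t_1t_2)$ divides $\Delta_L$ by Lemma \ref{cable} and Theorem \ref{fm}. For linking number $1$ the Torres formulas \cite{To} read $\Delta_L(t,1)\doteq\Delta_{K_1}(t)$ and $\Delta_L(1,t)\doteq\Delta_{K_2}(t)$. So $g$ divides both $\Delta_{K_1}$ and $\Delta_{K_2}$.
\end{proof}

\section{Wild links}\label{wild-section}

As in \cite{M21} and \cite{M24}, we will tell wild links from PL ones by a power series which is not of algebraic origin. Here it is a formal branch of the zero set of the Alexander polynomial. The knots that we use are variations on Fox's curve \cite{Fo} and Milnor's wild link \cite{Mi}.

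Let $m=2$, fix $\ell\ne0$, let $Q$ be the PL figure-eight knot, and take $\pi=t_2^2-3t_2+1$. Thus $\pi\nmid t_2^\ell-1$, and $H_*(S^3\but Q;D)$ is $D/(\pi)$, concentrated in degree $1$. In this section $K$ is a knot in $S^3\but Q$ with $\lk(K,Q)=\ell$, and $V_K=S^3\but(K\cup Q)$.

\begin{lemma}\label{prime}
(a) There is a symmetric prime $\q(K)\ne(u)$ of $R$ such that $\hat H_*(V_K)$ is $R/\q(K)$, concentrated in degree $1$.

(b) For each $k$ the ideal $\q(K)+(u^k)$ is a locally constant function of $K$ in the $C^0$ topology.
\end{lemma}

\begin{proof}[Proof. (a)]
Apply Lemma \ref{removal} to $K$ inside an exterior of $Q$. We get $H_*(V_K;R_1)\cong H_*(S^3\but Q;D)$. So the completed chain complex of $V_K$ is perfect. Its Betti numbers over the residue field of $R$ are $1$ in degrees $1$ and $2$, and zero otherwise. As $R$ is local, the complex is homotopy equivalent to $R\xrightarrow{\delta}R$, where $\delta|_{u=0}\doteq\pi$. Thus $\delta$ and $u$ generate the maximal ideal, and $R/(\delta)$ is a DVR with uniformizer $u$. Set $\q(K)=(\delta)$.

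Both $H_1(V_K;R_k)$ and $H^2(V_K;R_k)$ are isomorphic to $R/(\delta,u^k)$. They are conjugate to each other by duality and Lemma \ref{removal}(b), the torus around $Q$ being acyclic. So $(\bar\delta,u^k)=(\delta,u^k)$ for all $k$, whence $(\bar\delta)=(\delta)$.
\end{proof}

\begin{proof}[(b)]
Choose a cycle $z$ generating $H_1(V_K;R_k)$ and a chain bounded by $\delta z$. Both are supported in a compact connected polyhedron $M\subset V_K$. If $K'$ is close enough to $K$, then it is homotopic to $K$ in the complement of $M\cup Q$. So the two coefficient systems agree on $M$, and $z$ defines a class in $H_1(V_{K'};R_k)$ which is annihilated by $\delta$.

This class maps to a generator of $H_1(V_{K'};R_1)\cong H_1(S^3\but Q;D)$. Hence it generates $H_1(V_{K'};R_k)\cong R/\big(\q(K')+(u^k)\big)$. Therefore $\q(K)+(u^k)\subset\q(K')+(u^k)$. Both ideals have colength $k$, so they coincide.
\end{proof}

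For a prime $\q$ let $\kappa(\q)$ be the field of fractions of $R/\q$. Suppose that $K$ is PL. By the proof of Lemma \ref{prime}(a), $H_1(V_K;\kappa(\q))$ is one-dimensional if $\q=\q(K)$ and is zero otherwise. A null-homologous loop in $V_K$ defines a class in $H_1\big(V_K;\kappa(\q(K))\big)$, up to a unit; we call the loop {\it live} if this class is nonzero.

Live loops exist. Indeed, $t_1-1$ annihilates $H_0(V_K;\Lambda)$ and is invertible in $\kappa=\kappa(\q(K))$, so the map $H_1(V_K;\Lambda)\otimes\kappa\to H_1(V_K;\kappa)$ is onto.

A {\it crossing disk} is a PL disk in $S^3\but Q$ which meets $K$ transversely in two interior points of opposite signs. We call it live if its boundary is live.

\begin{lemma}\label{moves}
Let $K$ be PL.

(a) Let $K'$ be obtained from $K$ by a full twist along a live crossing disk. Then $\q(K')\ne\q(K)$, and the disk is live for $K'$.

(b) Let $U\subset S^3\but Q$ be a connected open set containing a live loop and a subarc $\alpha$ of $K$. Then there is a PL ball in $U$ which meets $K$ in two subarcs of $\alpha$ and has a live crossing disk in its interior.
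\end{lemma}

\begin{proof}[Proof. (a)]
Let $c$ be the boundary of the disk, let $E$ be the exterior of $K\cup Q\cup c$, and let $\mu,\lambda$ be the meridian and the longitude of $c$. The exteriors of $K\cup Q$ and $K'\cup Q$ are the fillings of $E$ along $\mu$ and $\mu\pm\lambda$. They induce the same coefficient system on $E$, which is trivial on the torus around $c$.

Let $\q$ be $\q(K)$ or $\q(K')$, and let $\kappa=\kappa(\q)$ and $H=H_1(E;\kappa)$. The field $\kappa$ has an involution, and the other two boundary tori of $E$ are acyclic over it. So by duality $\mu$ and $\lambda$ span a one-dimensional subspace of $H$. Also
\[H_1(V_K;\kappa)=H/\langle\mu\rangle,\qquad H_1(V_{K'};\kappa)=H/\langle\mu\pm\lambda\rangle.\]

First take $\q=\q(K)$. Since $c$ is live, $\lambda\notin\langle\mu\rangle$. Hence $\mu=0$ and $H=\langle\lambda\rangle$. So $H_1(V_{K'};\kappa)=0$, that is, $\q(K')\ne\q(K)$.

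Next take $\q=\q(K')$. Now $H/\langle\mu\rangle=0$, whereas $H/\langle\mu\pm\lambda\rangle\ne0$. So the latter space is generated by $\mu=\mp\lambda$, and $c$ is live for $K'$.
\end{proof}

\begin{proof}[(b)]
Base the live loop $g$ near $\alpha$, using a path in $U\but K$, and let $a$ be a meridian of $\alpha$ based at the same point. Represent $g$ by an embedded arc in $U$ which meets $K$ only in its endpoints, two nearby points of $\alpha$. A thin regular neighborhood of this arc is a ball meeting $K$ in two subarcs of $\alpha$.

A suitably twisted band along the slightly extended arc is a crossing disk in this ball, and its boundary is freely homotopic to $aga^{-1}g^{-1}$. The class of this loop is $(t_1-1)[g]$ up to a unit, which is nonzero.
\end{proof}

\begin{proposition}\label{continuum}
The primes $\q(K)$, where $K$ ranges over knots that are locally PL except at one point, form a set of the cardinality of the continuum.
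\end{proposition}

\begin{proof}
For every binary word $s$ of length $n$ we construct a PL knot $K_s\colon S^1\to S^3\but Q$ and a PL ball $B_s\subset S^3\but Q$ of diameter at most $2^{-n}$. The ball will have a live crossing disk in its interior, and $F_s=K_s^{-1}(B_s)$ will consist of two arcs of lengths at most $2^{-n}$.

For the empty word apply Lemma \ref{moves}(b) to any PL knot $K$ with $U=S^3\but Q$, shrink the ball by an ambient isotopy, and reparametrize. Given $K_s$, leave it as it is if $i=0$, and twist it along the live disk in $B_s$ if $i=1$. In both cases the disk is live, by Lemma \ref{moves}(a). Apply Lemma \ref{moves}(b) to the interior of $B_s$, shrink the new ball by an ambient isotopy supported there, and reparametrize within $F_s$. This gives $K_{si}$ and $B_{si}$. Note that $K_{si}=K_s$ outside $F_s$, that $K_{si}(F_s)\subset B_s$, and that $F_{si}$ lies in one component of $F_s$.

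For $\sigma\in\{0,1\}^{\mathbb N}$ the knots $K_s$, as $s$ runs over the initial segments of $\sigma$, converge uniformly to a map $K_\sigma$, which depends continuously on $\sigma$. The sets $F_s$ shrink to a single point $p$, and $K_\sigma(p)$ is the common point of the balls $B_s$. On $S^1\but F_s$ the map $K_\sigma$ coincides with $K_s$ and avoids $B_s$. So $K_\sigma$ is an embedding, locally PL except at $p$.

By Lemma \ref{prime}(b), the map $\sigma\mapsto\q(K_\sigma)$ is continuous for the metrizable topology in which two primes are close when they agree modulo a high power of $u$. Appending $0$ to a word does not change the ambient isotopy class of $(K_s,Q)$. Hence by continuity and Lemma \ref{moves}(a),
\[\q(K_{s000\dots})=\q(K_s)\ne\q(K_{s1})=\q(K_{s100\dots})\]
for every $s$. So the fibers of our map are closed and nowhere dense. By Baire's theorem its image is uncountable. Being compact and metrizable, the image has the cardinality of the continuum, which is also the cardinality of $R$.
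\end{proof}

\begin{proof}[Proof of Theorem \ref{wild}]
By Proposition \ref{continuum} there are continuum many knots $K$, each locally PL except at one point, whose primes $\q(K)$ are transcendental and pairwise distinct. Let $K$ be one of them, and let $\q=\q(K)$.

Suppose that $L_0=(K,Q)$ is $I$-equivalent to a link $L_1$ whose second component is PL, and consider the decomposition \eqref{pieces}. Its gluing tori are acyclic over each $R_k$, since $t_2-1$ is a unit. So Proposition \ref{key}, applied to $N_1$, and the Mayer--Vietoris sequence give
\[\eps_\q(V_0)+\eps_\q(V_1)+\eps_\q(Y_2)=0.\]
Here $\eps_\q(V_0)=1$ by Lemma \ref{prime}(a), and $\eps_\q(Y_2)=0$ by Lemma \ref{branch}(a). Thus $\eps_\q(V_1)=1$. By Lemma \ref{branch}(a) again, $L_1$ is not a PL link. If $L_1=(K',Q)$, then Lemma \ref{prime}(a) gives $\q(K')=\q$. So distinct links of our family are not $I$-equivalent.
\end{proof}

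\end{document}
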